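\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\bz}{\mathbf{z}}
\numberwithin{equation}{section}

\begin{document}

\title{\LARGE Finite Time Collapse of Viscous Gaseous Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that viscosity does not prevent gravitational collapse. We consider the vacuum free boundary problem for the spherically symmetric Navier-Stokes-Poisson system, with any adiabatic exponent $1<\gamma<\frac43$, any constant viscosity and any total mass. We construct data, smooth and of positive density inside the star, for which the central density becomes infinite in finite time. The solution continues past that time. A point mass forms at the center and absorbs more than any prescribed fraction, less than one, of the star.
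\end{abstract}

\section{Formulation and Main Result}

A viscous gaseous star obeys the Navier-Stokes-Poisson system
\begin{equation}
\begin{split}
\rho_t+\nabla\cdot(\rho\mathbf u)&=0,\\
(\rho\mathbf u)_t+\nabla\cdot(\rho\mathbf u\otimes\mathbf u)+\nabla p&=-\rho\nabla\Phi+\mu\Delta\mathbf u,\\
\Delta\Phi&=4\pi\rho,
\end{split}
\end{equation}
where $p=A\rho^\gamma$ and $A,\mu>0$ are constants. For spherically symmetric motion, $\mathbf u=u(t,r)\mathbf x/r$, it becomes
\begin{equation}\label{nsp}
\rho_t+\frac1{r^2}(r^2\rho u)_r=0,\qquad
\rho\Big(u_t+uu_r+\frac m{r^2}\Big)=S_r,\qquad
S=\mu\Big(u_r+\frac{2u}r\Big)-p,
\end{equation}
for $0<r<R(t)$. Here $m$ is the mass inside the sphere of radius $r$:
\begin{equation}\label{mass}
m(t,r)=m_*(t)+4\pi\int_0^r\rho\,s^2ds .
\end{equation}
The central point mass $m_*$ is zero while the solution is regular. On the vacuum boundary $r=R(t)$ we require
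\begin{equation}\label{bc}
\dot R=u,\qquad S=\beta\,\frac ur,
\end{equation}
with a constant $0\le\beta<3\mu$. The choice $\beta=2\mu$ gives the condition $\mu u_r=p$ of \cite{J}. A stress free Newtonian fluid with shear viscosity $\mu_1>0$ and bulk viscosity $\mu_2>0$ corresponds to $\mu=\frac43\mu_1+\mu_2$ and $\beta=4\mu_1$.

Jang \cite{J} proved local well-posedness of this problem in a class that contains the Lane-Emden stars. She raised two further questions: the stability of these stars, and global well-posedness. The stars turned out to be unstable for $\frac65<\gamma<\frac43$, by Jang and Tice \cite{JT}, and stable for $\frac43<\gamma<2$, by Luo, Xin and Zeng \cite{LXZ}. For $\frac65<\gamma\le\frac43$, global weak solutions are known under restrictions on the mass and the energy \cite{KL,C}. Large global solutions of a model with density dependent viscosities are studied in \cite{WZZ}. These works leave open whether a viscous star can collapse.

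Without viscosity, collapse is better understood. For $\gamma=\frac43$ there are the homologous solutions of \cite{GW,M}. For $1\le\gamma<\frac43$ there are self-similar solutions of infinite mass \cite{GHJ2,GHJS}. The work closest to ours is that of Guo, Had\v zi\'c and Jang \cite{GHJ}. For $1<\gamma<\frac43$ they constructed Euler-Poisson stars that stay near a pressureless (dust) solution and are gradually absorbed by the origin.

With viscosity, the known singularities are of other kinds. They arise from vacuum inside the viscous domain \cite{X}, from explicit solutions without pressure \cite{Y}, or from implosion without gravity \cite{MRRS,BCG}, which concentrates no mass. To our knowledge, no solution of (\ref{nsp})--(\ref{bc}) with positive interior density was known to blow up in finite time, and none was known to form a point mass.

We call data $(\rho_{in},u_{in})$ on $[0,R_{in}]$ \emph{admissible} if the following hold:
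\begin{itemize}
\item $\rho_{in}$ is continuous, positive on $[0,R_{in})$ and zero at $R_{in}$;
\item $u_{in}\in H^1(0,R_{in})$;
\item $\rho_{in}$ and $u_{in}\mathbf x/r$ are smooth in the open ball.
\end{itemize}
Let $r(t,\xi)$ be the position of the particle that starts at radius $\xi$. Then $u=r_t$, the mass $m$ depends on $\xi$ only, and (\ref{nsp}) reads
\begin{equation}\label{lag}
\rho\,r^2r_\xi=\rho_{in}\xi^2,\qquad \rho_{in}\xi^2\Big(r_{tt}+\frac m{r^2}\Big)=r^2S_\xi .
\end{equation}

\begin{definition}
A strong solution is a solution of (\ref{lag}) and (\ref{bc}), with $m_*=0$ and $r(t,0)=0$, such that on compact time intervals $r_\xi$ and $1/r_\xi$ are bounded, $u_\xi\in L^2_tL^\infty_\xi$, and $\xi\sqrt{\rho_{in}}\,r_{tt}\in L^2_tL^2_\xi$.
\end{definition}

The solutions of \cite{J} are strong in this sense. It is convenient to label particles also by
\[
z=\big(\tfrac92m\big)^{1/3},
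\]
and to place the collapse at $t=0$.

\begin{theorem}\label{main}
Let $1<\gamma<\frac43$, and let $n>\frac3{4-3\gamma}$ be an even integer. Let $(\rho^\circ,u^\circ)$ be any admissible data, of total mass $M$, and let $0<m_0<m_1<M$. Then there are $\tau,T,\ell>0$ and admissible data of mass $M$, equal to $(\rho^\circ,u^\circ)$ outside the sphere enclosing the mass $m_1$, with the following properties.

\begin{itemize}
\item[(i)] With these data at $t=-\tau$, there is a unique strong solution on $[-\tau,0)$. It is smooth and has positive density for $0\le r<R(t)$.

\item[(ii)] The solution blows up at $t=0$. As $t\uparrow0$ and $z\to0$,
\[
r\sim z\,(|t|+\ell z^n)^{2/3},\qquad u\sim-\sqrt{\frac{2m}r},\qquad
\rho\sim\frac1{6\pi\,(|t|+\ell z^n)\big(|t|+(1+\frac{2n}3)\ell z^n\big)},
\]
where $\sim$ means that the ratio tends to one. If $n\ge8$, the kinetic energy and the binding energy $\int\frac mr\,dm$ are comparable to $|t|^{\frac5n-\frac23}$, and so tend to infinity.

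\item[(iii)] The solution extends to $[-\tau,T]$ as a solution of (\ref{nsp})--(\ref{bc}) that is smooth for $0<r<R(t)$ and satisfies $m(t,R(t))=M$. The point mass $m_*$ is continuous and strictly increasing on $[0,T]$, and
\[
m_*(t)\sim\tfrac29\,(t/\ell)^{3/n}\ \text{ as }t\downarrow0,\qquad m_*(T)>m_0 .
\]
For fixed $t>0$ and $r\to0$, we have $u\sim-\sqrt{2m_*/r}$, and $\rho$ is comparable to $r^{-3/2}$.

\item[(iv)] If $\rho^\circ$ is comparable to $(R_{in}-r)^{\frac1{\gamma-1}}$ near the boundary, then $\rho$ is comparable to $(R(t)-r)^{\frac1{\gamma-1}}$ there for all $t\in[-\tau,T]$.
\end{itemize}
\end{theorem}

For $\frac65<\gamma<\frac43$ we may take $(\rho^\circ,u^\circ)$ to be a Lane-Emden star. The data are then smooth inside and static near the boundary. Hence the global well-posedness question of \cite{J} has a negative answer throughout this range.

Taking $m_1$ small shows that every star can be made to collapse by rearranging an arbitrarily small part of its mass. Taking $m_0$ close to $M$ makes nearly the whole star collapse to a point.

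The range of $\gamma$ cannot be enlarged upwards. If $\gamma>\frac43$, or if $\gamma=\frac43$ and $M$ is small, the energy inequality and the bound $\int\frac mr\,dm\le CM^{2/3}\int\rho^{4/3}d\mathbf x$ keep the binding energy bounded.

Our data are selected by adjusting $n/2$ parameters, and we do not claim that they form an open set. Nor do we claim uniqueness after $t=0$.

To explain the proof, we write
\[
r=z\,\theta^{2/3}
\]
and regard $\theta(t,\cdot)$ as a radial function of $\bz\in\mathbb R^5$, with $z=|\bz|$. From now on $\nabla$ and $\Delta=\partial_z^2+\frac4z\partial_z$ refer to $\mathbb R^5$, and $\partial_t$ is taken along particles. Since $4\pi\rho r^2r_z=\frac23z^2$,
\begin{equation}\label{rho}
\rho=\frac1{4\pi\theta N},\qquad N=\tfrac32\theta+z\theta_z,\qquad
\Lambda\equiv-\frac{\rho_z}{z\rho}=\frac{\Delta\theta+|\nabla\theta|^2/\theta}{N}.
\end{equation}
We have $S=-\mu\rho_t/\rho-p$, so $S_z=z(\mu\Lambda_t+\gamma p\Lambda)$. The momentum equation becomes
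\begin{equation}\label{theta}
\theta_{tt}=\frac{\theta_t^2-1}{3\theta}+9\pi\theta^{5/3}(\mu\Lambda_t+\gamma p\Lambda).
\end{equation}
Without the last term, $\theta=H(z)-t$ is a solution for every $H$. It describes dust in free fall, in which the particle $z$ reaches the center at time $H(z)$. If $H\approx z^n$, then pressure and viscosity are smaller than gravity by factors of at most $C\theta^{4a}$ and $C\theta^{2/3}$ respectively, where
\begin{equation}
4a\equiv\frac83-2\gamma-\frac2n\in\Big(0,\frac23\Big).
\end{equation}
The idea that a flat dust profile dominates the pressure comes from \cite{GHJ}. There the equation is solved backwards from the singularity, which viscosity does not allow.

We solve forwards, using two estimates. The first is a weighted energy estimate of very high order $k$. It loses a power of $\theta$ that does not depend on $k$, so after interpolation the loss in $C^{n+2}$ is negligible. The second treats (\ref{theta}) in $C^n$ as an ordinary differential equation in time.

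The only growing modes are the Taylor coefficients of $\theta$ at the center of order less than $n$. We remove them by a topological argument of the type used in \cite{BK,MZ}. For flat profiles under dissipation, compare \cite{OP}. To pass beyond $t=0$, we modify the equation so that particles approach the center exponentially instead of reaching it, and we prove estimates that are uniform in the modification.

Section 2 introduces the modified problem. Section 3 treats the outer part of the star, and Section 4 contains the high order estimate. Section 5 closes the estimates, and Section 6 proves Theorem \ref{main}.

\section{Approximate Scheme}

Define $z_1$ by $m_0=\frac29z_1^3$. We shall choose a large integer $k$ and then small numbers $\eta$, $d$, $\tau$, in this order, with $d\le\eta$. Finally, $0<\ve<\tau/4$.

Constants denoted by $C$, or implied by $\lesssim$ and $\approx$, are independent of all these parameters. Constants $C_k$ may depend on $k$, and constants $C_\eta$ on $k$ and $\eta$. We write $o(1)$ for a quantity that tends to zero with $\tau$ for fixed $\eta$ and $d$. All bounds are uniform in $\ve$ and in the parameter $b$ introduced below. Note that $n\ge4$.

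\medskip
\noindent{\bf Initial data.} Set
\[
\varpi=\sqrt{(z^2-z_1^2)^2+d^2},\qquad s=z^2-z_1^2+\varpi,\qquad H=(zs)^n,
\]
\[
\delta=s(0)^n,\qquad T=2H(z_1)=2(z_1d)^n,
\]
and take $\tau\le\delta$. The function $s$ is positive and increasing. For $z\le z_1+3\eta$,
\begin{equation}\label{s}
s\le2\varpi\lesssim1,\qquad s\lesssim\eta,\qquad |\nabla^js|\le C_j\,s\varpi^{-j},\qquad
zH_z=nH\Big(1+\frac{2z^2}\varpi\Big)\approx\frac H\varpi .
\end{equation}
For $z\le z_1/2$ we have $\varpi\approx1$ and $s^n\approx\delta$. The purpose of this choice is that, for small $d$, all particles with $z\le z_1$ collapse before those with $z\ge z_1+\eta/2$ have moved appreciably.

Let $\zeta$ be a smooth cutoff, equal to $1$ for $z\le z_1/4$ and to $0$ for $z\ge z_1/2$. For $b=(b_0,b_2,\dots,b_{n-2})$ in the cube $Q=[-1,1]^{n/2}$, we prescribe at $t=-\tau$, for $z\le z_1+2\eta$,
\begin{equation}\label{data}
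\theta=H+\zeta\Big(\tau+\sum_jb_j\,\tau^{1+a}(\delta/\tau)^{j/n}z^j\Big),\qquad\theta_t=-1 .
\end{equation}

Take $\eta$ so small that $\frac29(z_1+3\eta)^3<m_1$. For $z\ge z_1+3\eta$, each particle keeps the position $r^\circ(z)$ and the velocity that it has in the given star. On $[z_1+2\eta,z_1+3\eta]$ we interpolate position and velocity with a monotone cutoff. For small $\eta$ we have $zH^{2/3}<r^\circ$ there, so the position is strictly increasing in $z$. For $z\ge z_1+\eta/2$ the data do not depend on $b$ or $\tau$, and they converge smoothly as $d\to0$.

\medskip
\noindent{\bf The modified equation.} Fix a smooth function $\vt_1$ with $0\le\vt_1'\le1$, such that $\vt_1(x)=x$ for $x\ge1$ and $\vt_1(x)=\frac12$ for $x\le0$. Define two functions of $\theta\in\mathbb R$ by
\[
\vt=\ve\,\vt_1(\theta/\ve),\qquad \frac{q'}q=\frac1\vt,\qquad q=\theta\ \text{ for }\theta\ge\ve .
\]
Since $q/\vt$ is nondecreasing in $\theta$, we have $0<q\le\vt$. We replace (\ref{rho}) and (\ref{theta}) by
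\[
N=\tfrac32\vt+\bz\cdot\nabla\theta,\qquad\rho=\frac{\vt}{4\pi q^2N},\qquad
\Lambda=\frac{\Delta\theta+(2-\vt')|\nabla\theta|^2/\vt}N,
\]
\begin{equation}\label{app}
\theta_{tt}=\frac{\theta_t^2-1}{3\vt}+F,\qquad
F=9\pi\vt q^{2/3}\Big(\mu\Lambda_t+\gamma\frac{q^2}{\vt^2}\,p\Lambda\Big).
\end{equation}
Where $\theta\ge\ve$, this is the original equation. Put $w=\theta_t+1$. Then
\begin{equation}\label{w}
w_t=\frac{w(w-2)}{3\vt}+F,\qquad F=\kappa\Delta w+c_1\Delta\theta+G,
\end{equation}
where
\[
\kappa=\frac{9\pi\mu\vt q^{2/3}}N,\qquad c=\frac{9\pi\gamma q^{8/3}p}{\vt N},\qquad c_1=c-\kappa\frac{N_t}N,\qquad
G=(\kappa\partial_t+c_1)\frac{(2-\vt')|\nabla\theta|^2}\vt .
\]
Here $\kappa$ and $c$ are functions of $(\bz,\theta,\nabla\theta)$. The functions $c_1$ and $G$ depend in addition, affinely, on $(w,\nabla w)$.

We also remove the vacuum. We change the data in a neighborhood of $R_{in}$ that shrinks as $\ve\to0$. The new data are smooth up to $R_{in}$, have positive density, satisfy the boundary condition, and converge to the old data in $C^0\times H^1$. The labels now fill a ball $\mathcal B\subset\mathbb R^5$. On $\partial\mathcal B$, condition (\ref{bc}) prescribes $w_z$ as an affine function of $w$, with coefficients that are smooth in $(\theta,\theta_z)$.

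While $N>0$, (\ref{w}) is a uniformly parabolic equation for $w$, and $\theta$ is obtained from $w$ by integration in time. The Schauder estimates \cite[Chapter IV]{LSU} and the contraction principle give a unique local solution with $\theta,w\in C^{2+\alpha,1+\alpha/2}$, where $\alpha=\frac12$. It is radial and depends continuously on $b$. It continues as long as these norms and $1/N$ stay bounded.

The next lemma shows that the solution is smooth inside $\mathcal B$. It uses the effective velocity of Kanel' \cite{K}.

\begin{lemma}\label{reg}
Let $V\subset\mathcal B$ be open. Suppose that on $[-\tau,t_1)\times V$, with $t_1\le 1$, the functions $\theta$, $\nabla\theta$, $1/N$, $1/q$ are bounded, and $w$ is bounded in $C^{\alpha,\alpha/2}$. Then every derivative of $\theta$ is bounded on $[-\tau,t_1)\times V'$ for $V'\Subset V$. The bound depends only on $V'$, $V$, the assumed bounds, the data on $V$, and the derivatives of $\vt$ on the range of $\theta$.
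\end{lemma}

\begin{proof}
By (\ref{app}), the function $Y=\mu\Lambda-\theta_t/(9\pi\vt q^{2/3})$ solves $Y_t=a_1Y+a_2$, where $a_1,a_2$ are smooth functions of $(\bz,\theta,\nabla\theta,w)$. Hence $\Lambda$ and $\Delta\theta$ are bounded. Since $\theta$ is Lipschitz in time, it follows that $\nabla\theta\in C^{\alpha,\alpha/2}$ locally in $V$. The equation for $Y$ then gives $\Delta\theta\in C^{\alpha,\alpha/2}$.

Now (\ref{w}) is a linear parabolic equation for $w$ with H\"older coefficients, so $\nabla^2w$ and $\nabla^2\theta$ are locally in $C^{\alpha,\alpha/2}$. Each repetition of the last two steps, for the differentiated equations, gains one spatial derivative. Time derivatives are then bounded by the equation.
\end{proof}

\noindent{\bf Scales and the bootstrap assumption.} For $z\le z_1+2\eta$ define
\[
\Theta=\vt+zH_z,\qquad L=(z^n+\vt s^{-n})^{1/n},\qquad\lambda=\frac{\vt L}\Theta .
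\]
The local time scale is $\vt$ and the local length scale is $\lambda$. For fixed $z$, $\lambda$ is increasing in $\vt$.

Suppose that $\theta_t<0$. Then $\vt\lesssim\tau+H\lesssim s^n$, and $\vt\lesssim H$ for $z\ge z_1/2$. Using (\ref{s}) separately for $z\le z_1/2$ and for $z\ge z_1/2$, we obtain
\begin{equation}\label{sc}
q\le\vt\lesssim\eta^n,\qquad z\le L\lesssim1,\qquad\Theta\approx\frac{s^nL^n}\varpi,\qquad\vt\lesssim\lambda\lesssim\varpi L .
\end{equation}
Also $|\nabla^jH|\le C_js^nL^n(\varpi L)^{-j}$, while $\vt/\lambda\approx s^nL^n/(\varpi L)$. Therefore
\begin{equation}\label{H}
|\nabla^jH|\le C_j\,\vt\lambda^{-j}\qquad(j\ge1).
\end{equation}

Let $K=2+\max_{j\le n}C_j$, with the constants of (\ref{H}). Our assumption $(K)$ is that, for $z\le z_1+2\eta$ and $1\le j\le n$,
\[
|w|\le\tfrac1{10},\qquad\tfrac12\Theta\le N\le2\Theta,\qquad|\nabla^j\theta|\le K\vt\lambda^{-j},\qquad|\nabla^jw|\le\lambda^{-j},
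\]
and that
\[
\theta\ge\tfrac12(|t|+H)\quad\text{in }\ \mathcal R\equiv\{t\le-2\ve,\ z\le z_1/2\}.
\]

We measure the deviation from dust, and its growing modes, by
\[
\psi=\theta+t-H,\qquad B_j(t)=\frac{\partial_z^j\psi(t,0)}{j!\,|t|^{1+a}(\delta/|t|)^{j/n}}\qquad(j=0,2,\dots,n-2).
\]
By (\ref{data}), $B(-\tau)=b$.

\begin{prop}\label{apriori}
The parameters $k,\eta,d,\tau$ can be chosen so that the following holds for all $\ve<\tau/4$ and $b\in Q$. The inequalities $(K)$ are strict at $t=-\tau$. Suppose that the solution satisfies $(K)$ on $[-\tau,t_1)$, where $t_1\le T$, and that $B(t)\in Q$ for all $t\le-2\ve$ in this interval. Then the solution extends beyond $t_1$, and $(K)$ is strict on $[-\tau,t_1]$.
\end{prop}

The hypotheses of this proposition are in force in Sections 3--5.

\section{Boundary Estimates}

Here we consider the particles with $z\ge z_1+\eta/2$. We label them by their initial radius $\xi\in[\xi_1,R_{in}]$, and norms are taken over this interval. The estimate is based on the effective viscous flux $S$; compare \cite{H}.

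\begin{lemma}\label{outer}
If $d$ is small, depending on $\eta$, then on these particles $\theta\ge1/C_\eta>\ve$, both $r_\xi$ and $r/\xi$ lie in $[\frac12,2]$, and
\begin{equation}\label{out}
\sup_t\|u\|_{H^1}^2+\int_{-\tau}^{t_1}\big(\|\sqrt{\rho_{in}}\,u_t\|_{L^2}^2+\|u_\xi\|_{L^\infty}^2\big)dt\le C_\eta .
\end{equation}
On $z_1+\eta\le z\le z_1+2\eta$, the derivatives of $\theta$ of order at most $k+3$ are bounded by $C_\eta$. For fixed $\ve$, the functions $\theta,w$ are bounded in $C^{2+\alpha,1+\alpha/2}$ near $\partial\mathcal B$.
\end{lemma}

\begin{proof}
We argue by continuity, and assume the bounds on $r_\xi$ and $r/\xi$. They give $\theta\ge1/C_\eta$ and $p\le C_\eta$. Since $\ve<\delta$, we have $\theta>\ve$ for small $d$, so (\ref{lag}) holds. At $\xi_1$, assumption $(K)$ and equation (\ref{w}) bound $u$, $u_t$ and $S$ by $C_\eta$.

Let $D=u_r+2u/r=(S+p)/\mu$, where $u_r=u_\xi/r_\xi$. Then
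\[
(r^2u)_\xi=r^2r_\xi D,\qquad(r^2u_t)_\xi=r^2r_\xi\Big(D_t+u_r^2+\frac{2u^2}{r^2}\Big),\qquad p_t=-\gamma pD .
\]
The first identity and (\ref{lag}) give
\begin{equation}\label{pt}
\begin{gathered}
\|u\|_{H^1}\le C_\eta(1+\|S\|_{L^2}),\qquad\|u_\xi\|_{L^\infty}\le C_\eta(1+\|S\|_{L^\infty}),\\
\|S\|_{L^\infty}\le C_\eta(1+\|\sqrt{\rho_{in}}\,u_t\|_{L^2}).
\end{gathered}
\end{equation}

Set
\[
\mathcal E_B=\frac1{2\mu}\int S^2r^2r_\xi\,d\xi-\frac\beta2R\dot R^2 .
\]
Multiply (\ref{lag}) by $u_t$ and integrate by parts, which is justified by mollifying in time. By (\ref{bc}),
\[
\begin{split}
\frac{d\mathcal E_B}{dt}+\int\rho_{in}\xi^2u_t^2\,d\xi
={}&\int S\Big(\frac{DS}{2\mu}+\frac{\gamma pD}\mu-u_r^2-\frac{2u^2}{r^2}\Big)r^2r_\xi\,d\xi\\
&-\int\rho_{in}\xi^2\frac{m\,u_t}{r^2}\,d\xi-\frac\beta2\dot R^3-(r^2Su_t)(\xi_1).
\end{split}
\]
The right side is at most
\[
C_\eta(1+\|S\|_{L^\infty})(1+\|S\|_{L^2}^2)+C_\eta\|\sqrt{\rho_{in}}\,u_t\|_{L^2}.
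\]
By the Cauchy-Schwarz inequality,
\[
R^2|\dot R|\le\frac1\mu\Big(\frac{R^3}3\int S^2r^2r_\xi\,d\xi\Big)^{1/2}+C_\eta .
\]
Since $\beta<3\mu$, it follows that $\mathcal E_B+C_\eta$ is comparable to $1+\|S\|_{L^2}^2$. Using (\ref{pt}), we arrive at
\[
\frac{d\mathcal E_B}{dt}+\frac12\int\rho_{in}\xi^2u_t^2\,d\xi\le C_\eta(\mathcal E_B+C_\eta)^2 .
\]
Initially $\mathcal E_B\le C_\eta$, and $T+\tau\to0$ as $d\to0$. This proves (\ref{out}). Consequently $|r_\xi-1|+|r/\xi-1|\le C_\eta\sqrt{T+\tau}$, which closes the continuity argument.

On any interval where $\rho_{in}$ is bounded below, (\ref{out}) bounds $u$ in $C^{1/2,1/4}$. Lemma \ref{reg} then gives the interior bounds.

For fixed $\ve$, the density is bounded below up to the boundary. Since $\theta$ is radial, the proof of Lemma \ref{reg} bounds $\theta_z$ and $\theta_{zz}$ in $C^{\alpha,\alpha/2}$ up to $\partial\mathcal B$. The boundary condition bounds $w_z$ on $\partial\mathcal B$, so its coefficients are Lipschitz in time. The boundary Schauder estimate gives the last claim.
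\end{proof}

\section{Interior Estimates}

\begin{lemma}\label{force}
If $k$ is large and then $\eta,d,\tau$ are small, then
\begin{equation}\label{F}
|\nabla^jF|\le q^{2a}\vt^{-1}\lambda^{-j}\qquad\text{for }z\le z_1+\eta,\quad0\le j\le n .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the size of the coefficients.} The strengths of viscosity and pressure relative to gravity are $\epsilon_v=\kappa\vt/\lambda^2$ and $\epsilon_p=c\vt^2/\lambda^2$. We use $(K)$, (\ref{sc}) and $L^n\ge\vt s^{-n}\gtrsim q$ to get
\[
\epsilon_v\approx q^{2/3}\frac\Theta{L^2}\lesssim q^{2/3},\qquad
\epsilon_p\approx q^{\frac83-2\gamma}\Big(\frac\vt\Theta\Big)^{\gamma-1}L^{-2}\lesssim q^{4a}.
\]
Hence
\begin{equation}\label{small}
\epsilon_*\equiv\epsilon_v+\epsilon_p\lesssim q^{4a}\lesssim\eta^{4an}.
\end{equation}

Since $z/\lambda\le\Theta/\vt$, assumption $(K)$ gives
\[
\vt|N_t|+\lambda|\nabla N|+\vt\lambda|\nabla N_t|\lesssim N .
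\]
With $\tilde c=c+\kappa/\vt$, it follows that
\begin{equation}\label{coef}
|c_1-\tilde c|\lesssim\frac\kappa\vt,\qquad|\tilde c_t|\lesssim\frac{\tilde c}\vt,\qquad
|\nabla\kappa|\lesssim\frac\kappa\lambda,\qquad|\nabla c_1|\lesssim\frac{\tilde c}\lambda .
\end{equation}

\emph{Step 2: localization.} By $(K)$, (\ref{s}) and (\ref{sc}), the gradients of $\log\vt$, $\log q$, $\log L$ and $\log\Theta$ are $O(1/\lambda)$. In particular, $\lambda$ is Lipschitz.

Fix a time and a point $\bz_0$ with $|\bz_0|\le z_1+\eta$, and mark the values at this point by the subscript $0$. For a small fixed $\varrho$, these functions are comparable to their central values on the ball
\[
V_0=\{|\bz-\bz_0|<\varrho\lambda_0\}.
\]
This ball lies in $\{z<z_1+2\eta\}$, because $\lambda\lesssim\varpi\lesssim|z-z_1|+d$. By Vitali's lemma, a family of such balls with bounded overlap covers $\{z\le z_1+\eta\}$.

On $V_0$ we use the variable $y=(\bz-\bz_0)/\lambda_0$ and the unknown
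\[
U=(U_1,U_2)=\big((\theta-\theta_0)/\vt_0,\ w\big).
\]
Derivatives and norms of $U$ refer to $y$, on $|y|<\varrho$. By $(K)$, $\|U\|_{C^2}\lesssim1$.

The ratios $\vt/\vt_0$ and $q/q_0$ are functions of $U_1$. On the range of $U_1$, each of their derivatives is bounded uniformly in $\ve$. Moreover
\[
\frac N{\Theta_0}=\frac{3\vt}{2\Theta_0}+\frac{\bz}{L_0}\cdot\nabla U_1,\qquad
\frac{\vt_0N_t}{\Theta_0}=\frac{3\vt_0}{2\Theta_0}\vt'\,(U_2-1)+\frac{\bz}{L_0}\cdot\nabla U_2,
\]
and $\bz/L_0$ is affine in $y$ with bounded coefficients. Therefore
\begin{equation}\label{loc}
\vt_0F=\epsilon_{v,0}\,(f_1\Delta U_2+f_2\Delta U_1+f_3)+\epsilon_{p,0}\,(f_4\Delta U_1+f_5).
\end{equation}
The $f_i$ are functions of $(y,U,\nabla U)$, and each of their derivatives is uniformly bounded at the values that occur. The functions $f_4,f_5$ do not involve $U_2$.

\emph{Step 3: the energy estimate.} Let $k>n+5$, and let $\nu\ge6$ be a number to be fixed. With integrals over $\{z\le z_1+2\eta\}$, define
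\[
W=\lambda^{2k-5}q^\nu,\qquad e=|\nabla^kw|^2+\vt^{-2}|\nabla^k\theta|^2+\tilde c\,|\nabla^{k+1}\theta|^2,
\]
\[
\mathcal E=\int We\,d\bz,\qquad\mathcal G=\int\frac{We}\vt\,d\bz,\qquad\mathcal D=\int W\kappa\,|\nabla^{k+1}w|^2d\bz .
\]
Since $\theta_t\le-\frac9{10}$ and $\lambda$ is nonincreasing in time,
\begin{equation}\label{W}
W_t\le-\frac{9\nu}{10}\frac W\vt,\qquad|\nabla W|\le C_{k,\nu}\frac W\lambda .
\end{equation}
A spatial derivative $\partial$ of order $k$, applied to (\ref{w}), gives
\begin{equation}\label{diff}
\partial w_t=\kappa\Delta\partial w+c_1\Delta\partial\theta+\frac{2(w-1)}{3\vt}\,\partial w-\frac{w(w-2)\vt'}{3\vt^2}\,\partial\theta+\mathcal N_\partial .
\end{equation}
We multiply by $W\partial w$, sum over $\partial$, and integrate the first two terms by parts. The boundary terms are at most $C_\eta$, by Lemma \ref{outer}.

The first term produces $-\mathcal D$. In the second we write $c_1=\tilde c+(c_1-\tilde c)$ and use $\nabla\partial w=\nabla\partial\theta_t$. The part with $\tilde c$ produces the time derivative of the last term of $e$. By (\ref{coef}), the other part is at most
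\[
C\int W\frac\kappa\vt\,|\nabla^{k+1}w|\,|\nabla^{k+1}\theta|\,d\bz\le\frac14\mathcal D+C\mathcal G .
\]
The terms in which a derivative falls on $W$, $\kappa$ or $c_1$ are at most $C_{k,\nu}\sup\sqrt{\epsilon_*}\,(\mathcal D+\mathcal G)$. The third and fourth terms of (\ref{diff}) contribute at most $C\mathcal G$. So do $\tilde c_t$ and the time derivative of $\vt^{-2}|\nabla^k\theta|^2$. Hence
\begin{equation}\label{en}
\frac12\frac{d\mathcal E}{dt}+\frac34\mathcal D+\Big(\frac{9\nu}{20}-C_*\Big)\mathcal G
\le C_{k,\nu}\,\eta^{2an}(\mathcal D+\mathcal G)+\sum_\partial\int W|\mathcal N_\partial||\partial w|\,d\bz+C_\eta .
\end{equation}
The essential point is that $C_*$ depends on neither $k$ nor $\nu$. We now fix $\nu\ge6$ with $\frac{9\nu}{20}\ge C_*+1$.

For $z\ge z_1+\eta$, the remainder $\mathcal N_\partial$ is bounded by $C_\eta$. On a ball $V_0$, put
\[
X^2=\|\nabla^kU\|_{L^2}^2+\epsilon_{*,0}\|\nabla^{k+1}U_1\|_{L^2}^2,\qquad
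X_D^2=\epsilon_{v,0}\|\nabla^{k+1}U_2\|_{L^2}^2 .
\]
Up to factors $C_k$, the contributions of $V_0$ to $\mathcal G$ and $\mathcal D$ are $q_0^\nu\vt_0^{-1}X^2$ and $q_0^\nu\vt_0^{-1}X_D^2$.

We apply the standard Moser product, composition and commutator estimates, using $\|U\|_{C^2}\lesssim1$. The part of $\vt_0\lambda_0^k\mathcal N_\partial$ that comes from $w(w-2)/(3\vt)$ has $L^2_y$ norm at most $C_k(1+\|U\|_{H^{k-1}})$. By (\ref{loc}), the part that comes from $F$ has norm at most
\[
C_k\,\epsilon_{v,0}\|\nabla^{k+1}U_2\|_{L^2}+C_k\,\epsilon_{*,0}\big(1+\|U\|_{H^k}+\|\nabla^{k+1}U_1\|_{L^2}\big).
\]
By interpolation, $\|U\|_{H^{k-1}}\le\sigma X+C_{k,\sigma}$ for every $\sigma>0$. Therefore
\[
\int_{V_0}W|\mathcal N_\partial||\partial w|\,d\bz\le\frac{q_0^\nu}{\vt_0}\Big\{C_k(\sigma+\eta^{2an})(X^2+X_D^2)+C_{k,\sigma}\Big\}.
\]
We sum over the balls. Since $q\le\vt\lesssim\lambda$ and $\nu\ge6$,
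\[
\sum\frac{q_0^\nu}{\vt_0}\lesssim\int\frac{q^\nu}{\vt\lambda^5}\,d\bz\lesssim1 .
\]
For $\sigma$ and $\eta$ small, depending on $k$, (\ref{en}) thus gives $\frac{d\mathcal E}{dt}\le C_\eta$.

At $t=-\tau$ we have $w=0$. The derivatives of $\psi$ of order at least $n$ are then supported in $z_1/4\le z\le z_1/2$, where they are $o(1)\delta$ and $\vt\approx\delta$. Together with (\ref{H}), this gives $\lambda^{2k}e\le C_k$, and so $\mathcal E(-\tau)\le C_k$. Choosing $d$ with $C_\eta(T+\tau)\le1$, we conclude that $\mathcal E(t)\le C_k$.

\emph{Step 4: interpolation.} On every ball $V_0$ we now have $\|U\|_{H^k}\le C_kq_0^{-\nu/2}$. Since $U$ is bounded, the Gagliardo-Nirenberg inequality gives
\[
\|U\|_{C^{n+2}}\le C_k\,q_0^{-\nu(n+2)/(2k-5)} .
\]
Fix $k$ so that $\nu(n+2)\le a(2k-5)$. By (\ref{loc}), (\ref{small}) and the Moser estimate in $C^n$,
\[
\|\vt_0F\|_{C^n_y}\le C\epsilon_{*,0}\big(1+\|U\|_{C^{n+2}}\big)\le C_k\,q_0^{3a}.
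\]
For small $\eta$ we have $C_kq_0^a\le1$, and (\ref{F}) follows.
\end{proof}

\section{Closing the Estimates}

With (\ref{F}) in hand, we integrate along particles.

\begin{lemma}\label{wl}
For $z\le z_1+\eta$ and $0\le j\le n$, we have $|\nabla^jw|\lesssim q^{2a}\lambda^{-j}$.
\end{lemma}

\begin{proof}
We use induction on $j$. Apply a derivative $\partial$ of order $j$ to the first equation of (\ref{w}). The coefficient of $\partial w$ is $-\frac{2-w}{3\vt}$ if $j=0$, and $-\frac{2-2w}{3\vt}$ if $j\ge1$. Apart from $\partial F$, every other term contains a factor $\nabla^iw$ with $i<j$. By $(K)$ and (\ref{F}),
\[
|\partial w|_t\le-\frac3{5\vt}|\partial w|+\frac C\vt\,q^{2a}\lambda^{-j}.
\]
On the other hand, $\lambda$ is nonincreasing, $\theta_t\ge-\frac{11}{10}$ and $a<\frac16$. Hence
\[
(q^{2a}\lambda^{-j})_t\ge-\frac2{5\vt}\,q^{2a}\lambda^{-j}.
\]
So $5Cq^{2a}\lambda^{-j}$ is a supersolution, and $w=0$ initially.
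\end{proof}

\begin{lemma}\label{pl}
In $\mathcal R$ we have $\theta=(1+o(1))(|t|+H)$. For $z\le z_1+\eta$ and $1\le j\le n$,
\begin{equation}\label{psi}
|\nabla^j\psi|\le\sigma_0\,\vt\lambda^{-j},\qquad\sigma_0=C\eta^{2an}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
In $\mathcal R$, assumption $(K)$ gives $\theta\ge\ve$ and $H\le2\theta$. So
\begin{equation}\label{early}
\vt=q=\theta\approx\Theta,\qquad\lambda\approx(\theta/\delta)^{1/n}.
\end{equation}
Since $\psi_t=w$, Lemma \ref{wl} gives
\begin{equation}\label{top}
|\partial_t\nabla^n\psi|\lesssim\delta\,\theta^{2a-1}\lesssim\delta\,|t|^{2a-1}.
\end{equation}
By (\ref{data}), $\nabla^n\psi=o(1)\delta$ initially, and therefore throughout $\mathcal R$.

The derivatives of $\psi$ of odd order vanish at the center. Those of even order less than $n$ are controlled by $B\in Q$. Taylor's formula gives
\begin{equation}\label{tay}
|\nabla^j\psi|\le o(1)\,\delta^{j/n}(|t|+\delta z^n)^{1-j/n}\quad\text{in }\mathcal R,\qquad0\le j\le n .
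\end{equation}
This proves both claims in $\mathcal R$, with $\sigma_0=o(1)$.

To treat the remaining points, fix $z$. Let $t_0=-2\ve$ if $z\le z_1/2$, and $t_0=-\tau$ otherwise. At time $t_0$, (\ref{psi}) holds with $\sigma_0=o(1)$. For $t\ge t_0$,
\begin{equation}\label{late}
\ve/2\le\vt\lesssim\ve+H .
\end{equation}
Hence $s^nL^n\approx\ve+H$ and $\Theta\approx\ve+zH_z$. Thus $L$ and $\Theta$ are constant in time up to bounded factors.

Since $\vt$ is nonincreasing and $j\ge1$, the function
\[
g=\vt\lambda^{-j}=\vt^{1-j}(\Theta/L)^j
\]
satisfies $g(t')\lesssim g(t)$ for $t_0\le t'\le t$. Also $(q^{2a})_t\approx-q^{2a}/\vt$. By Lemma \ref{wl},
\[
|\nabla^j\psi(t)|\le o(1)g(t_0)+C\int_{t_0}^tg\,\frac{q^{2a}}\vt\,dt'\le\big(o(1)+Cq(t_0)^{2a}\big)g(t).
\]
Finally, $q\lesssim\eta^n$ by (\ref{sc}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let first $z\le z_1+\eta$. For small $\eta$, Lemma \ref{wl} improves the bounds on $w$ in $(K)$. By (\ref{H}) and (\ref{psi}), $|\nabla^j\theta|\le(K-1)\vt\lambda^{-j}$. Next,
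\begin{equation}\label{N}
N=\tfrac32\vt+zH_z+z\psi_z,\qquad|z\psi_z|\le\sigma_0\frac{L\vt}\lambda=\sigma_0\Theta .
\end{equation}
This improves the bounds on $N$. Lemma \ref{pl} improves the lower bound on $\theta$ in $\mathcal R$.

For $z_1+\eta\le z\le z_1+2\eta$, Lemma \ref{outer} shows that $\psi$ and $w$ are at most $C_\eta(T+\tau)$ in $C^n$. So the same improvements hold there if $d$ is small.

At $t=-\tau$ we have $w=0$, (\ref{tay}) follows directly from (\ref{data}), and $\nabla\psi=0$ for $z\ge z_1/2$. Hence $(K)$ is strict initially.

Finally, fix $\ve$. Then $q$ is bounded below, and $(K)$ and (\ref{w}) make $w$ Lipschitz for $z\le z_1+2\eta$. Lemmas \ref{reg} and \ref{outer} bound $1/N$ and the $C^{2+\alpha,1+\alpha/2}$ norms on all of $\mathcal B$. So the solution extends beyond $t_1$.
\end{proof}

\section{Collapsing Solutions}

We first choose the parameter $b$.

\begin{lemma}\label{shoot}
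If $\tau$ is small, then for each $\ve<\tau/4$ there is $b^\ve\in Q$ whose solution exists and satisfies $(K)$ on $[-\tau,T]$, with $B(t)\in Q$ for $t\le-2\ve$.
\end{lemma}

\begin{proof}
By Proposition \ref{apriori}, it suffices to find $b$ such that $B$ does not reach $\partial Q$ up to time $-2\ve$. Suppose instead that every $b\in Q$ has a first time $t(b)\le-2\ve$ with $B\in\partial Q$.

Up to that time, $(K)$ holds and $\theta(t,0)\approx|t|$. Lemma \ref{wl} and (\ref{early}) give
\[
|t|\,\frac{dB_j}{dt}=\Big(1+a-\frac jn\Big)B_j+O(|t|^a).
\]
For small $\tau$, it follows that $|B_j|$ has a positive derivative whenever $|B_j|=1$.

By Lemma \ref{reg} and interpolation, $B$ depends continuously on $(t,b)$. Since the exit is transversal, $t(b)$ is continuous. Moreover $t(b)=-\tau$ for $b\in\partial Q$. Thus $b\mapsto B(t(b))$ is a retraction of $Q$ onto $\partial Q$, which contradicts Brouwer's theorem.
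\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Passage to the limit.} Let $\ve\to0$ along a sequence for which $b^\ve$ converges. The data converge to admissible data of mass $M$, which agree with $(\rho^\circ,u^\circ)$ for $z\ge z_1+3\eta$.

By $(K)$ and $\vt\lesssim\lambda$, the solutions $\theta^\ve$ are uniformly Lipschitz on $[-\tau,T]\times\{z\le z_1+2\eta\}$. A subsequence converges uniformly to a function $\theta$ with $-\frac{11}{10}\le\theta_t\le-\frac9{10}$.

On a compact subset of $\{\theta>0\}$, and at all earlier times on the same particles, we have $\vt=q=\theta^\ve$ for small $\ve$. There Lemma \ref{reg} applies uniformly in $\ve$. Hence $\theta$ is a smooth solution of (\ref{theta}) on $\{\theta>0\}$. It satisfies $N\approx\Theta$ and the estimates of Section 5.

For $z\ge z_1+\eta/2$ we use Lemmas \ref{outer} and \ref{reg}. Along a further subsequence, $r$ and $u$ converge smoothly in the interior and, by (\ref{out}), uniformly up to the boundary. The functions $\sqrt{\rho_{in}}\,u_t$ converge weakly in $L^2$. So we can pass to the limit in the identity
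\[
S(t,\xi)=\beta\frac{\dot R}R-\int_\xi^{R_{in}}\frac{\rho_{in}\,\xi'^2}{r^2}\Big(u_t+\frac m{r^2}\Big)d\xi' ,
\]
which gives (\ref{bc}). The bounds of Lemma \ref{outer} persist. In particular, near the boundary $\rho\approx\rho_{in}(\xi)$ and $R-r\approx R_{in}-\xi$. This proves (iv).

\medskip
\emph{The solution before the collapse.} Let $t\le0$. For $z\le z_1/2$ we have $\theta\approx|t|+H$. For $z_1/2\le z\le z_1+2\eta$ we have $\theta\ge H-2\tau\ge H/2$. So the limit is a strong solution on $[-\tau,0)$, and it is smooth with positive density inside the star.

By (\ref{top}), $\nabla^n\theta$ extends continuously to $t=0$ near the center. The number $\ell=\partial_z^n\theta(0^-,0)/n!$ equals $(1+o(1))\delta$, so it is positive. Since $B(t)\in Q$ for all $t<0$, Taylor's formula shows that
\[
\frac{\big|\theta-|t|-\ell z^n\big|+\big|z\theta_z-n\ell z^n\big|}{|t|+z^n}\longrightarrow0\qquad\text{as }t\uparrow0,\ z\to0 .
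\]
With (\ref{rho}), this gives the formulas for $r$ and $\rho$ in (ii). For the velocity,
\begin{equation}\label{ff}
u=\tfrac23z\,\theta^{-1/3}\theta_t=-(1-w)\sqrt{\frac{2m}r},\qquad|w|\lesssim\theta^{2a}.
\end{equation}
Up to bounded terms, both energies are comparable to $\int_0^1z^4(|t|+z^n)^{-2/3}dz$. For $n\ge8$ this is comparable to $|t|^{\frac5n-\frac23}$. This proves (ii).

\medskip
\emph{The point mass.} Let $t\ge0$ and $z\le z_1+\eta$. By (\ref{late}) and (\ref{N}),
\[
|z\psi^\ve_z|\le C\sigma_0(\ve+zH_z).
\]
Since $\sigma_0$ is small, the limit satisfies $\theta_z\ge\frac12H_z$ almost everywhere. Thus $\theta$ is strictly increasing in $z$ and strictly decreasing in $t$. Also $\theta(0,0)=0$ and $\theta(t,z_1+\eta)>0$. It follows that $\theta(t,\cdot)$ has a unique zero $z_*(t)$, which is continuous and strictly increasing in $t$.

For $z>z_*(t)$ we have $r_z>0$, and $r=z\theta^{2/3}\to0$ as $z\downarrow z_*(t)$. These particles therefore fill the interval $0<r<R(t)$, and
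\[
\tfrac29z^3=\tfrac29z_*(t)^3+4\pi\int_0^r\rho\,s^2ds .
\]
So (\ref{nsp}) and (\ref{mass}) hold with $m_*=\frac29z_*^3$.

Since $\theta(T,z_1)\le H(z_1)-\frac9{10}T<0$, we have $m_*(T)>m_0$. Since $|\theta_t+1|\lesssim\theta^{2a}$ while $\theta>0$,
\[
t\sim\theta(0,z_*(t))\sim\ell\,z_*(t)^n\qquad\text{as }t\downarrow0 .
\]
This gives the growth law for $m_*$. The behavior of $u$ and $\rho$ as $r\to0$ follows from (\ref{ff}), (\ref{rho}), $\theta=(r/z)^{3/2}$ and $N\approx\theta+zH_z$. This proves (iii).

\medskip
\emph{Uniqueness.} The argument is close to that of \cite{J}. Put $\|\phi\|^2=\int_0^{R_{in}}(\xi^2\phi_\xi^2+\phi^2)\,d\xi$. A strong solution satisfies
\[
\int\rho_{in}\xi^2u_t\phi\,d\xi+\mathcal A_r(u,\phi)=\int p\,(r^2\phi)_\xi\,d\xi-\int\rho_{in}\xi^2\frac{m\phi}{r^2}\,d\xi,
\]
where
\[
\mathcal A_r(u,\phi)=\mu\int\frac{(r^2u)_\xi(r^2\phi)_\xi}{r^2r_\xi}\,d\xi-\beta\,(ru\phi)(R_{in}).
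\]
By the Cauchy-Schwarz inequality, as in Lemma \ref{outer},
\[
\mathcal A_r(\phi,\phi)\ge\Big(\mu-\frac\beta3\Big)\int_0^R\Big(\phi_r+\frac{2\phi}r\Big)^2r^2dr
\ge\Big(\mu-\frac\beta3\Big)\int_0^R(r^2\phi_r^2+2\phi^2)\,dr .
\]

Let $r$ and $\bar r$ be two strong solutions with the same data, on a compact time interval. The ratios $r_\xi$, $r/\xi$, $\bar r_\xi$, $\bar r/\xi$ are bounded above and below, and $m\le C\xi^3$. We subtract the two identities and take $\phi=u-\bar u$. With constants that depend on the two solutions, we get
\[
\frac d{dt}\int\rho_{in}\xi^2(u-\bar u)^2d\xi+\frac1C\|u-\bar u\|^2\le C\big(1+\|\bar u_\xi\|_{L^\infty}^2\big)\|r-\bar r\|^2 .
\]
Since $\|r-\bar r\|^2(t)\le\tau\int_{-\tau}^t\|u-\bar u\|^2dt'$, Gronwall's inequality gives $r=\bar r$. This completes the proof of (i) and of the theorem.
\end{proof}

\end{document}
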